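# Carathéodory sets and extension sets in the polydisk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the totally geodesic analytic subvarieties of the polydisk, without assuming algebraicity, and show that every $H^\infty$-convex analytic Carathéodory set is one of them. Besides disks and Roman surfaces there is one further building block in each dimension $n\ge3$. This corrects and extends the recent classification of Kosiński and McCarthy. We also determine all subsets of the polydisk with the norm-preserving extension property.

## 1. Introduction

Let $\rho$ be the pseudo-hyperbolic distance on $\mathbb D$, and put $\rho_N(p,q)=\max_j\rho(p_j,q_j)$ on $\mathbb D^N$. All sets $V\subset\mathbb D^N$ below are nonempty.

- An analytic subvariety $V$ is a *Carathéodory set* if $\rho(f(p),f(q))\le\rho_N(p,q)$ for all $p,q\in V$ and all holomorphic $f:V\to\mathbb D$.
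- It is *totally geodesic* if any two of its points lie on a holomorphic disk $\mathbb D\to V$ one of whose coordinates is an automorphism.
- A set $V$ has the *extension property* if every $F\in H^\infty(\mathbb D^N)$ agrees on $V$ with some $G\in H^\infty(\mathbb D^N)$ of norm $\sup_V|F|$.
- The *hull* $\widehat V$ is the set of $z\in\mathbb D^N$ with $|F(z)|\le\sup_V|F|$ for all $F\in H^\infty(\mathbb D^N)$. We call $V$ *$H^\infty$-convex* if $\widehat V=V$. Algebraic subvarieties are $H^\infty$-convex.
- $V$ is a *graph over* $P$ if, after an automorphism of $\mathbb D^N$, it equals $\{(x,f(x)):x\in P\}$ with $f$ holomorphic.

### Previous results

The extension problem goes back to Rudin [14]. Holomorphic retracts, which are the graphs over polydisks [5], have the extension property. Agler and McCarthy [3] proved the converse for relatively polynomially convex subsets of $\mathbb D^2$. The converse also holds for algebraic curves [7, 12].

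Kosiński and Zwonek [10] showed that
$$K=\{x\in\mathbb D^3:x_1+x_2+x_3=x_1x_2+x_2x_3+x_3x_1\}$$
is totally geodesic but is not a retract. Up to automorphism, it is the only algebraic Carathéodory set in $\mathbb D^3$ that is not a retract [8].

The main theorem of Kosiński and McCarthy [9] states that three conditions on an *algebraic* subvariety of $\mathbb D^N$ are equivalent: being Carathéodory, being totally geodesic, and being a graph over a product of disks and Roman surfaces. They ask whether this holds for analytic subvarieties. They also ask whether $K$ and the other Roman surfaces have the extension property and satisfy an Andô inequality. No Carathéodory set without the extension property was known [8].

### The models

We identify $\mathbb D$ with the upper half-plane $\mathbb H$ when convenient. We write $f\sim g$ if $f=m\circ g$ for an automorphism $m$.

**Roman surfaces.** Let $a_j,b_j\in\mathbb R^3$ be such that the vectors $v_j=a_j\times b_j$ span $\mathbb R^3$. For $p\in\mathbb C^3$ put
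$$n(p)=\operatorname{Re}p\times\operatorname{Im}p,\qquad x_j(p)=\frac{b_j\cdot p}{a_j\cdot p},\qquad\text{so that}\quad \operatorname{Im}x_j(p)=\frac{v_j\cdot n(p)}{|a_j\cdot p|^2}.$$
A *Roman surface* is a nonempty set
$$L=\{(x_j(p))_j: v_j\cdot n(p)>0\text{ for all }j\}\subset\mathbb H^N.$$
After relabelling and changing coordinates, we may take $p=(1,x_1,x_2)$. The other coordinates are then linear fractional in $(x_1,x_2)$. This is a projective form of the definition in [9], whose compatibility condition says that the functions have a common singular point. We have moved that point to $(\infty,\infty)$, and we allow redundant coordinates.

**Simplex tubes.** Define the algebraic subvariety
$$\mathcal S_n=\Big\{\Big(\prod_{a\in S}x_a\Big)_{\emptyset\ne S\subset\{1,\dots,n\}}:\ x\in\mathbb H^n,\ \sum_a\arg x_a<\pi\Big\}\subset\mathbb H^{2^n-1}.$$
Here $\mathcal S_1$ is a disk. The surface $\mathcal S_2$ is the Roman surface with three coordinates, a copy of $K$.

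### New results

**Theorem A.** *Let $V$ be an analytic subvariety of $\mathbb D^N$.*

1. *$V$ is totally geodesic if and only if it is a graph over a product of disks, Roman surfaces and simplex tubes $\mathcal S_n$, $n\ge3$. Such a $V$ is a Carathéodory set.*
2. *If $V$ is an $H^\infty$-convex Carathéodory set, then it is totally geodesic.*
3. *For $n\ge3$, $\mathcal S_n$ is not a graph over a product of disks and Roman surfaces. Moreover, (2) fails without $H^\infty$-convexity, even in $\mathbb D^2$.*

A point counts as a graph over the empty product. By (3), the list in [9] is incomplete for $N\ge7$. The lemma of [9] asserting that two bounding functions depend on equal or disjoint pairs of variables fails for the coordinates $x_1x_2$ and $x_1x_3$ of $\mathcal S_3$.

**Theorem B.** *An arbitrary set $V\subset\mathbb D^N$ has the extension property if and only if $\widehat V$ is a retract or a graph over a single Roman surface. Every holomorphic function bounded by $1$ on a Roman surface extends to a function in the Schur–Agler class.*

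The Schur–Agler class consists of the holomorphic $G$ on $\mathbb D^N$ with $\|G(T)\|\le1$ for all commuting strict contractions $T_1,\dots,T_N$.

Thus $K$ has the extension property without being a retract, and $K\times\mathbb D$ is a Carathéodory set without the extension property. A holomorphic function vanishing on $K$ is divisible by the defining polynomial of $K$. So we also obtain the Andô inequality $\|P(T)\|\le\sup_K|P|$ for polynomials $P$ and commuting strict contractions satisfying the equation of $K$.

We use no results from [9]. We do use its idea of following directions in which $\dim V$ coordinates have equal speed until a further coordinate catches up. That idea develops the balanced pairs of [3].

Three standard facts are used without comment. A real-analytic set of codimension at least two does not separate a manifold. An irreducible analytic set stays connected when a proper analytic subset is removed. A holomorphic local isometry of $\mathbb D$ is the restriction of an automorphism.

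## 2. The models

**Proposition 2.1.** *Roman surfaces are totally geodesic. In particular, they are connected.*

*Proof.* Let $p,p'$ represent distinct points of $L$ at distance $r$. If $n(p)$ and $n(p')$ are parallel, both points lie on one half of a real projective line. That half lies in $L$, and each $x_j$ maps it conformally onto $\mathbb H$.

Otherwise, consider the real quadratic form
$$Q(v)=4\,(v\cdot n(p))(v\cdot n(p'))-(1-r^2)\det(v,p,\bar p')\det(v,\bar p,p').$$
From $1-\rho(x,x')^2=4\operatorname{Im}x\operatorname{Im}x'/|x-\bar x'|^2$ we get
$$Q(v_k)=|\det(v_k,p,\bar p')|^2\,\big(r^2-\rho(x_k(p),x_k(p'))^2\big)\ge0,$$
with equality for some $k=j$. The form is negative definite on the plane $n(p)^\perp$, and the $v_k$ span. So $Q$ has one positive and two negative squares.

The conic $Q=0$ contains $p$, $p'$ and $v_j$, so $x_j$ maps it isomorphically onto $\mathbb P^1$. Its half $\{\operatorname{Im}x_j>0\}$ is a disk containing $p$ and $p'$. For $z$ in this disk, $Q$ is definite on $n(z)^\perp$, hence negative definite. Therefore $v_k\cdot n(z)\neq0$ for every $k$, and the disk lies in $L$. ∎

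The next proof uses the supporting-functional description of geodesics in tube domains; compare Zając [16].

**Proposition 2.2.** *$\mathcal S_n$ is totally geodesic.*

*Proof.* Put $u_a=\log x_a$ and $u_0=i\pi-\sum_{a\ge1} u_a$. This identifies $\mathcal S_n$ with the convex set
$$U=\Big\{u\in\mathbb C^{n+1}:\ \sum u_a=i\pi,\ \operatorname{Im}u_a>0\Big\}.$$
For every nonempty proper $S\subset\{0,\dots,n\}$, the function $\exp\sum_{a\in S}u_a$ is a coordinate of $\mathcal S_n$ up to $\sim$.

Given $u\neq u'$ in $U$, Montel's theorem gives a least $r\in(0,1)$ for which there is a holomorphic $\psi:\mathbb D\to U$ with $\psi(0)=u$ and $\psi(r)=u'$. For measurable $g:\mathbb T\to\{g_a\ge0,\ \sum g_a=\pi\}$ put
$$\psi_g(\lambda)=\operatorname{Re}u+i\int_{\mathbb T}\frac{\zeta+\lambda}{\zeta-\lambda}\,g(\zeta)\,\frac{|d\zeta|}{2\pi}.$$
Then $\psi=\psi_f$ for some $f$. The pairs $(\psi_g(0),\psi_g(r))$ form a convex set.

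Suppose $(u,u')$ were in its relative interior. Then it would be attained by some $g$ with all $g_a\ge\delta>0$. For $r'<r$ close to $r$, the map $\psi_g(\lambda)+(\lambda/r')(u'-\psi_g(r'))$ would contradict minimality.

So $f$ maximizes a nonconstant functional $g\mapsto\int\sum h_ag_a$, where each $h_a$ is a real affine function of $(\zeta+r)/(\zeta-r)$. The $h_a$ are not all equal, and $f_a=0$ almost everywhere on $\{h_a<\max_bh_b\}$.

Divide $\mathbb T$ into maximal arcs on which one of the distinct functions $h_a$ is largest, and label each arc by that function. There are at least two arcs, because no $f_a$ vanishes almost everywhere. Two distinct functions agree at no more than two points, so labels never occur in the cyclic pattern $h,h',h,h'$.

It follows that some label occurs only once. Indeed, if a label repeats, take two equal labels with the fewest arcs between them; any label between them occurs only once.

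Let $S$ be the set of $a$ for which $h_a$ is such a label. Then $\sum_{a\in S}f_a$ equals $\pi$ on one arc and $0$ elsewhere. Hence $\exp\sum_{a\in S}\psi_a$ maps $\mathbb D$ conformally onto $\mathbb H$. ∎

Products of totally geodesic sets, and graphs over them, are totally geodesic. Totally geodesic sets are Carathéodory by the Schwarz lemma.

**Proof of Theorem A(3).** Each of the coordinates $x_1,\dots,x_n,\ x_1\cdots x_n$ of $\mathcal S_n$ tends to $\partial\mathbb H$ along some sequence on which all other coordinates converge in $\mathbb H$. So if $\mathcal S_n$ is a graph over a product, these $n+1$ coordinates belong to the base. Their differentials form a minimal dependent set. Hence they belong to a single factor, whose dimension is at least $n$.

For the second assertion we use a dominating sequence, as in Sibony's example [15]. Let $A\subset\mathbb D$ consist of $k^2$ equally spaced points on each circle $|z|=1-1/k$. Then $\sup_A|h|=\|h\|_\infty$ for all $h\in H^\infty(\mathbb D)$. The analytic set
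$$V=(A\times\mathbb D)\cup(\mathbb D\times A)$$
is not totally geodesic, since every disk in it is horizontal or vertical.

Choose norm-one functionals $\Lambda_z$ on $\ell^\infty(A)$ with $\Lambda_z(h|_A)=h(z)$. Given a holomorphic $f:V\to\mathbb D$, put $F(z,w)=\Lambda_z(f(\cdot,w)|_A)$. This function is bounded by $1$, is holomorphic in $w$, and equals $f$ for $w\in A$. Hence $F(z,w)=\Lambda_w(f(z,\cdot)|_A)$, which is holomorphic in $z$ and equals $f$ for $z\in A$. So $F$ extends $f$, and $V$ is a Carathéodory set. ∎

## 3. Producing geodesics

An index $j$ is *active* for a pair $p\ne q$ if $\rho(p_j,q_j)=\rho_N(p,q)$. Apply coordinate automorphisms so that the pairs $(p_j,q_j)$ are the same for all active $j$. Let $\Sigma(p,q)$ be the set on which all active coordinates are equal, and call their common value $\lambda$. Consider the condition

$$(\star)\qquad\text{for all }p\ne q\text{ in }V,\text{ the point }q\text{ is not isolated in }V\cap\Sigma(p,q).$$

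Totally geodesic sets satisfy $(\star)$, because a geodesic through $p$ and $q$ lies in $\Sigma(p,q)$.

**Lemma 3.1.** *Let $V$ be $H^\infty$-convex. Suppose $\rho(F(p),F(q))\le\rho_N(p,q)$ for $p,q\in V$ whenever $F\in H^\infty(\mathbb D^N)$ and $\sup_V|F|<1$. Then $V$ satisfies $(\star)$.*

*Proof.* Let $\mathcal A$ be the uniform closure of $H^\infty(\mathbb D^N)|_V$. Normalize so that $p_j=-t$ and $q_j=t>0$ for active $j$. The functional $f\mapsto f(q)-f(p)$ has norm $2t$, attained at each active $x_j$. Represent it by a measure $\mu$ of norm $2t$ on the spectrum of $\mathcal A$. Then $\mu$ is supported on the set $Y$ where the active coordinates are equal and unimodular.

For active $j$ we have $2tf(q)=\int(x_j+t)f\,d\mu$. Applying this to powers of $f$ gives $|f(q)|\le\sup_Y|f|$. So $q$ belongs to the spectrum $\widehat Y$ of the uniform closure of $\mathcal A|_Y$. Since $q\notin Y$, Shilov's idempotent theorem shows that $q$ is not isolated in $\widehat Y$.

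For $\chi\in\widehat Y$ near $q$, the point $z=(\chi(x_j))_j$ lies in $\mathbb D^N\cap\Sigma(p,q)$. Every $F\in H^\infty(\mathbb D^N)$ can be written as $F(z)+\sum(x_j-z_j)F_j$ with $F_j\in H^\infty(\mathbb D^N)$. So $\chi$ is evaluation at $z$, and $z\in\widehat V=V$. ∎

The rest of Theorem A now follows from the next theorem, whose proof occupies Sections 3–7.

**Theorem 3.2.** *An analytic subvariety satisfying $(\star)$ is a graph over a product of disks, Roman surfaces and simplex tubes.*

Fix such a $V$ with more than one point. We write $\|z\|=\max|z_j|$.

**Lemma 3.3.** *$V$ is irreducible. If $0$ is a regular point of $V$ and $q_0\in V\setminus\{0\}$, then there is $v\in T_0V$ with $\|v\|=1$ that agrees with $q_0/\|q_0\|$ in all coordinates active for $(0,q_0)$.*

*Proof.* Move an arbitrary point of $V$ to $0$. Let $W$ be an irreducible component other than $\{0\}$. Let $W'$ be $W$ with $0$ and the other components removed, and fix $q_0\in W'$. Among the $q\in W'$ for which $q/\|q\|$ agrees with $q_0/\|q_0\|$ in the coordinates active for $q_0$, choose one with the most active indices.

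By $(\star)$, $q$ lies on a positive-dimensional irreducible component $Y\subset W$ of $V\cap\Sigma(0,q)$. The set $\{|\lambda|=\|z\|\}$ is closed in the connected set $Y\cap W'$, and it is open by maximality. So $|\lambda|=\|z\|$ on $Y$. Thus $\lambda:Y\to\mathbb D$ is proper, hence onto, and $0\in Y\subset W$.

The point moved to $0$ was arbitrary, so $W=V$. For the second assertion, take a limit of $z/\lambda(z)$ as $z\to0$ in $Y$. ∎

**Reduction.** We argue by induction on $N$. Suppose some index is never the only active one. Deleting that coordinate is an isometry on $V$, so it is proper and injective. The image is analytic and satisfies $(\star)$. By induction the image has the required form. In particular it is a manifold, so $V$ is a holomorphic graph over it. We may therefore assume:

$$(\mathrm R)\qquad\text{each index is the only active index for some pair in }V.$$

Let $d=\dim V$. At a regular point $p$, put $\ell_j=dx_j/(1-|x_j|^2)\in T_p^*V$. In half-plane coordinates we use $\ell_j=dx_j/\operatorname{Im}x_j$, which differs only by unimodular factors and a common constant.

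We call a set of indices independent, a basis, and so on, if the corresponding $\ell_j$ are. If $B$ is a basis, we identify $\omega\in\mathbb T^B$ with the tangent vector on which $\ell_a=\omega_a$ for $a\in B$. Put
$$T_B(p)=\{\omega\in\mathbb T^B:\ |\ell_k(\omega)|<1\text{ for all }k\notin B\}.$$
The basis $B$ is *good at $p$* if $T_B(p)\ne\emptyset$, and *good* if this holds at some point. Being good at $p$ is an open condition on $p$.

**Lemma 3.4.** *If $\omega\in\overline{T_B(0)}$, there is a holomorphic $\gamma:\mathbb D\to V$ with $\gamma(0)=0$ and $\gamma_a(\lambda)=\omega_a\lambda$ for $a\in B$. If $|\ell_k(\omega)|=1$, then $\gamma_k$ is a rotation.*

*Proof.* By Montel's theorem we may assume $\omega\in T_B(0)$. The set $W=V\cap\{x_B\in\mathbb D\,\omega\}$ is a smooth curve near $0$. Let $C$ be its irreducible component through $0$, and write $x_B=\lambda\omega$ on $C$. For $k\notin B$ we have $|x_k/\lambda|<1$ near $0$.

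Suppose the set where all these inequalities hold is not dense in $C$. Then its boundary is uncountable, so it contains a point $q\neq0$ lying on no other component of $W$. All of $B$ and some $k\notin B$ are active for $(0,q)$. As $x_k/\lambda$ is not a unimodular constant on $C$, the point $q$ is isolated in $V\cap\Sigma(0,q)$. This contradicts $(\star)$.

Hence $\|z\|=|\lambda|$ on $C$. So $\lambda:C\to\mathbb D$ is proper and has a single, simple zero. Its inverse is $\gamma$. The last assertion is the Schwarz lemma. ∎

**Lemma 3.5.** *Let $p$ be a regular point at which no $\ell_i$ is a unimodular multiple of another. If $k$ is the only active index for some pair $(p,q)$ in $V$, then $k$ belongs to a basis that is good at $p$.*

*Proof.* We first prove a general claim. Let $Y$ be an irreducible $n$-dimensional subvariety of a polydisk. Let $f_1,\dots,f_m$ be holomorphic on $Y$, and suppose $\Pi=\{|f_i|\le1\text{ for all }i\}$ is compact with nonempty interior. *Then $f_I(\Pi)\cap\mathbb T^I$ has positive measure for some set $I$ of $n$ indices.*

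This is trivial for $n=0$. For $n>0$, discard the constant $f_i$. The boundary of $\Pi$ separates $Y_{\rm reg}$. So it contains an open piece of some hypersurface $\{|f_j|=1\}$ on which $df_j\ne0$. For every $\zeta$ in an arc, a component of $\{f_j=\zeta\}$ then satisfies the hypothesis in dimension $n-1$. Induction and Fubini's theorem give the claim.

Now take $p=0$. Apply the claim to the functions $x_i/q_k$ on a component of $V\cap\{x_k=q_k\}$ through $q$, and put $B=I\cup\{k\}$. By Lemma 3.3, the image under $(\ell_a)_{a\in B}$ of the unit ball of $T_0V$ meets $\mathbb T^B$ in a set of positive measure. So $B$ is a basis.

For $j\notin B$, the set $\{|\ell_j|=1\}\subset\mathbb T^B$ is null, since otherwise $\ell_j$ would be a unimodular multiple of some $\ell_a$. So $B$ is good at $p$. ∎

By (R), no two coordinates satisfy $x_i\sim x_j$. So the points $p$ allowed in Lemma 3.5 are dense, and **every index belongs to a good basis**.

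It follows that $dx_i\wedge dx_j\not\equiv0$ for $i\ne j$. Otherwise, apply Lemma 3.4 to a good basis containing $i$. It gives $x_j=f(x_i)$ on $V$ with $f:\mathbb D\to\mathbb D$ holomorphic, contrary to (R). In particular $V=\mathbb D$ if $d=1$. **Assume from now on that $d\ge2$.**

Let $V^\circ$ be the set of regular points at which every set of indices that is independent somewhere is independent. It is open, dense and connected. For $p\in V^\circ$, almost every pair $(p,q)$ has just one active index. So **there is a good basis at every point of $V^\circ$**.

## 4. Walls

For an open arc $I\subset\partial\mathbb H$ with distinct endpoints, let $e_I$ be an automorphism of $\mathbb H$ mapping $I$ onto $(-\infty,0)$. Then $\arg e_I$ is $\pi$ times the harmonic measure of $I$.

Call $\{a,b,k\}$ a *Roman triple* if $x_k\sim e_I(x_a)e_J(x_b)$ on $V$ for some arcs $I,J$. This property is symmetric in the three indices. We call $I\times J$ the *rectangle* of $x_k$.

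The function $e_I(x_a)e_J(x_b)$ has two singular points, the north-west and south-east corners of its rectangle. Its level curves are the curves of bidegree $(1,1)$ through these points. Consequently:

> **(4.1)** If two such functions have no common singular point, then each has degree two on a generic level curve of the other.

For a Roman triple we have $\ell_k=A\ell_a+A'\ell_b$ with
$$|A|:|A'|:1=\sin\theta:\sin\theta':\sin(\theta+\theta'),\qquad \theta=\arg e_I(x_a),\quad\theta'=\arg e_J(x_b).$$
So $|A|,|A'|,1$ are the sides of a nondegenerate triangle. If $a,b$ belong to a basis $B$, the set $\{|\ell_k|=1\}\subset\mathbb T^B$ therefore consists of two hypersurfaces $\omega_a/\omega_b=\text{const}$. These are the *walls* of $B$. The components of the complement of all walls are its *chambers*.

**Lemma 4.1.** *If $x_k$ is a real rational function of the half-plane coordinates $x_a,x_b$, of degree one in each, then $\{a,b,k\}$ is a Roman triple.*

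*Proof.* The level curves form a pencil of $(1,1)$-curves with two base points, counted with multiplicity. Distinct base points differ in both coordinates. If they are real and distinct, move them to $(0,\infty)$ and $(\infty,0)$. Then $x_k$ is a real Möbius function of $x_ax_b$, and the triple is Roman.

If they are conjugate, the relation becomes $x_k^{\pm1}=x_ax_b^{\pm1}$ in suitable disk coordinates. If they coincide, it becomes $\pm x_k=x_a\pm x_b$ in suitable half-plane coordinates. In these cases either the surface misses the tridisk, or one coordinate is a holomorphic function $\mathbb D^2\to\mathbb D$ of the other two. The latter contradicts (R). ∎

**Lemma 4.2.** *Let $z=\alpha(x,y)$ be a holomorphic germ with $\alpha_x\alpha_y\ne0$. Suppose its graph contains infinitely many curves through the base point on which $y$ and $z$ are complex Möbius functions of $x$. Then $\alpha$ is rational, of degree one in each variable.*

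*Proof.* After Möbius changes of the three variables, $\alpha=x+y+R_3+R_4+\cdots$ with $R_j$ homogeneous of degree $j$. Parametrize one of the curves by $z$. The terms of order at most two show that
$$x=\frac{sz}{1-\kappa s'z},\qquad y=\frac{s'z}{1+\kappa sz},\qquad s'=1-s,\quad s\ne0,1,$$
for some $\kappa$. Put $g(s)=-R_3(s,s')/(ss')$. The terms of orders three and four give
$$\kappa^2=g(s),\qquad \kappa\,(ss')^2\,\frac{dg}{ds}=R_4(s,s').$$
By the first equation, infinitely many values of $s$ occur. If $g$ were nonconstant, the two equations would make it the square of a rational function. That is impossible, since $g$ has only simple poles on $\mathbb P^1$.

So $g$ is constant. Every curve satisfies $z(1+gxy)=x+y$, and hence so does the surface. ∎

**Proposition 4.3.** *The following hold for all $p$ in a residual subset of $V^\circ$, whose points we call generic.*

1. *In a minimal linear relation $\sum c_j\ell_j=0$, the $|c_j|$ are distinct.*
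2. *If $k\notin B$ and $\overline{T_B(p)}\cap\{|\ell_k|=1\}$ contains a real hypersurface of $\mathbb T^B$, then $k$ forms a Roman triple with two elements of $B$.*
3. *Every chamber that meets $T_B(p)$ lies in $\overline{T_B(p)}$.*

*Proof.* (1) Locally $c_j=h_j(1-|x_j|^2)$ with $h_j$ holomorphic and nonvanishing. If $|c_i|=|c_j|$ on an open set, applying $\partial\bar\partial\log$ gives $|\ell_i|=|\ell_j|$, which is false.

(2) Fix $B$, $k$ and a small chart. Write $x_k=\alpha(x_1,\dots,x_r)$ and $\ell_k=\sum_{a\le r} A_a\ell_a$, where $1,\dots,r\in B$, $r\ge2$ and all $A_a\neq0$. Let $Z$ be the set of points in the chart where (1) and the hypothesis of (2) hold. We show that $Z$ is meagre unless $r=2$ and $\{1,2,k\}$ is Roman.

*Case $r\ge3$.* Move a point of $Z$ to $0$. By Lemma 3.4, the Hessian $Q$ of $\alpha$ at $0$ vanishes on a hypersurface of $\mathbb T^r$ on which $|\ell_k|=1$. After relabelling, this hypersurface is locally a graph over $(\omega_2,\dots,\omega_r)$.

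Fix $\omega_3,\dots,\omega_r$ in the corresponding open set, with $A'=\sum_{a\ge3}A_a\omega_a\ne0$. On the space of vectors $(v_1,v_2,v_3\omega_3,\dots,v_3\omega_r)$ put
$$w_1=A_1v_1,\quad w_2=A_2v_2,\quad w_3=A'v_3,\quad w_0=-w_1-w_2-w_3.$$
Then $Q$ vanishes at infinitely many points of the projective cubic
$$\frac1{w_0}+\frac{|A_1|^2}{w_1}+\frac{|A_2|^2}{w_2}+\frac{|A'|^2}{w_3}=0.$$

This cubic contains no line. It contains none of the lines $w_a=0$. On any other line the poles would have to cancel, so the $w_a$ would fall into two proportional pairs. Each pair would sum to zero and so have equal numerators. But $1,|A_1|,|A_2|$ are distinct.

The cubic is therefore irreducible, and $Q$ vanishes on the whole three-dimensional space. Varying $\omega_3,\dots,\omega_r$ gives $Q=0$. In the original disk coordinates this implies
$$\partial_1\partial_2\alpha+\frac{2\bar\alpha}{1-|\alpha|^2}\,\partial_1\alpha\,\partial_2\alpha=0\quad\text{on }Z.$$
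This real-analytic equation is not an identity, because $\bar\alpha/(1-|\alpha|^2)$ is not holomorphic. So $Z$ is meagre.

*Case $r=2$.* Suppose $Z$ is not meagre. By Lemma 3.4, the projection of each point of $Z$ lies on a curve $x_2=m(x_1)$, $x_k=n(x_1)$ in the graph of $\alpha$, with $m,n\in\operatorname{Aut}\mathbb D$.

For $\xi$ in a countable dense set, consider the pairs $(m,n)\in PSL_2(\mathbb C)^2$ with $(\xi,m(\xi))$ in the domain of $\alpha$ and $\alpha(x,m(x))=n(x)$ near $\xi$. They form an analytic subset $M_\xi$ of an open set.

Suppose every $M_\xi$ had dimension at most one. It would then meet the totally real manifold $(\operatorname{Aut}\mathbb D)^2$ in real dimension at most one. The curves would cover only a meagre set, a contradiction.

So some $M_\xi$ has dimension at least two. Fixing $m(\xi)$ gives infinitely many curves through one point, and Lemma 4.2 applies. The resulting rational function is real in half-plane coordinates, since it agrees with its reflection on infinitely many curves. Now apply Lemma 4.1.

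(3) Otherwise the boundary of $\overline{T_B(p)}$ separates the chamber. It then contains a hypersurface on which some $|\ell_k|=1$. By (2), this hypersurface lies in the walls, a contradiction. ∎

## 5. Rationality and splitting

Call two bases $J\cup\{k\}$ and $J\cup\{l\}$ *adjacent* if both of the following hold:

- $\{b,k,l\}$ is a Roman triple for some $b\in J$;
- at some generic point, $\overline{T_{J\cup\{k\}}}$ and $\overline{T_{J\cup\{l\}}}$ contain a common tangent vector.

Call two bases *equivalent* if they are joined by a chain of adjacencies.

Fix a generic point. For a tangent vector $v$ with all $|\ell_j(v)|\le1$, put
$$A(v)=\{j:|\ell_j(v)|=1\},\qquad F(v)=\{w:\ \max_j|\ell_j(w)|\le1,\ \ \ell_j(w)=\ell_j(v)\text{ for }j\in A(v)\}.$$
The face $F(v)$ is a convex body in a complex affine space. Call $v$ *simple* if $A(v)$ is independent.

By Proposition 4.3(1), no two $\ell_j$ that are nonconstant on $F(v)$ are unimodular multiples of each other there. So at a dense set of points of $\partial F(v)$, exactly one new index has modulus one. Iterating gives:

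> **(5.1)** There is $w\in F(v)$ with $A(w)=A(v)\cup J'$, where $J'$ is a basis modulo the span of $A(v)$.

This argument applies to any spanning system of functionals satisfying Proposition 4.3(1).

**Lemma 5.1.** *All good bases are equivalent.*

*Proof.* Let $v$ be simple. By (5.1), some sets $A(w)$ with $w\in F(v)$ are bases, and these are good. We show by induction on $m=\dim_{\mathbb C}F(v)$ that they lie in a single class $c(v)$. Write $J=A(v)$. The case $m=0$ is trivial.

Let $m=1$. Then $F(v)$ is an intersection of distinct disks. Its boundary is a cycle of arcs, each giving a basis $J\cup\{k\}$. These bases persist under small changes of $(\ell_j(v))_{j\in J}\in\mathbb T^J$. So we may assume that the list of pairs $(k,l)$ of consecutive arcs is locally constant in these parameters.

The meeting point of two consecutive arcs then sweeps out a hypersurface in $\overline{T_{J\cup\{k\}}}\cap\{|\ell_l|=1\}$. Since $l$ is independent of $J$, Proposition 4.3(2) shows that the two bases are adjacent.

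Let $m\ge2$. Let $\partial_1F$ be the dense set of $u\in\partial F(v)$ with $|A(u)|=|J|+1$. By induction $c(u)$ is defined on $\partial_1F$, and it is locally constant. Every basis in question belongs to some $c(u)$.

We show that $c$ is constant on $\partial_1F$ near a point $w\in\partial F(v)$ in two situations.

- *$A(w)$ is a basis.* Then $c(u)$ is the class of $A(w)$ for $u$ near $w$.
- *$A(w)$ does not span.* By (5.1), choose $w'\in F(w)$ with $A(w')=A(w)\cup J'$, where $J'\ne\emptyset$. For $u\in F(v)$ near $w$, define $u'$ by $\ell_j(u')=\ell_j(u)$ for $j\in A(w)$ and $\ell_j(u')=\ell_j(w')$ for $j\in J'$. Then $A(u')=A(u)\cup J'$. Fix an interior point $u_0$ of $F(v)$ near $w$. The vector $u_0'$ is simple and $\dim F(u_0')<m$. For $u\in\partial_1F$ near $w$, the simple vector $u'$ lies in $F(u)\cap F(u_0')$. So $c(u)=c(u_0')$.

The remaining points $w$ lie in finitely many proper real-analytic subsets of $m$-dimensional tori. They have codimension at least $m\ge2$ in the sphere $\partial F(v)$. So $c$ is constant on $\partial_1F$, which completes the induction.

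Taking $v=0$ shows that all bases good at one generic point are equivalent. Finally, $V^\circ$ is connected, and each of its points has a good basis that stays good nearby. ∎

It follows that **every half-plane coordinate is a real rational function of $x_B$, for every good basis $B$**. So $V$ is an irreducible component of $X\cap\mathbb H^N$, where $X\subset\mathbb C^N$ is an irreducible $d$-dimensional algebraic variety defined over $\mathbb R$.

For a good basis $B$, let $\Gamma_B$ be the graph on $B$ in which $a$ and $b$ are neighbours if they lie in a Roman triple.

**Lemma 5.2.** *If some $\Gamma_B$ is disconnected, then $V=V_1\times V_2$, where both factors have positive dimension and satisfy $(\star)$.*

*Proof.* Write $B=B_1\sqcup B_2$ with no edges between the parts. Let $B'$ be adjacent to $B$ through a vector $v$, with $k\in B_1$ replaced by $l$. The triple $\{b,k,l\}$ has $b\in B_1$. So $B_1$ and $B_1'=B'\setminus B_2$ generate the same field of functions.

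Rotating all $\omega_a$, $a\in B_2$, by a common angle preserves each chamber of $B$. So it preserves $\overline{T_B}$, and all $|\ell_j|\le1$ on the orbit of $v$. An edge between $B_1'$ and $B_2$ would force $|A|+|A'|\le1$ for its Roman triple, which is false. So $B'$ splits in the same way as $B$.

By Lemma 5.1, every coordinate is a rational function of $x_{B_1}$ or of $x_{B_2}$. Thus $X$ is a product, and so is the component $V$.

To check $(\star)$ for $V_1$, let $p\ne q$ in $V_1$ be at distance $r$. Take a disk from Lemma 3.4 for $B$, and let $\gamma$ be its $V_2$-component. Apply $(\star)$ to the pair $(p,\gamma(r))$, $(q,\gamma(0))$. All of $B_2$ is active, and $x_{B_2}$ is a chart on $V_2$ at $\gamma(0)$. So points of the slice near $(q,\gamma(0))$ are determined by their $V_1$-components. Hence $q$ is not isolated in $V_1\cap\Sigma(p,q)$. The factor $V_2$ is treated in the same way. ∎

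By induction, **we may assume that every $\Gamma_B$ is connected**.

## 6. Corners, and dimension two

We now use half-plane coordinates. Choose a nonempty smooth Zariski-open set $X^\circ\subset X$, defined over $\mathbb R$, with two properties:

- generically independent sets of the $dx_j$ are independent throughout $X^\circ$;
- for each good $B$, $x_B$ identifies $X^\circ$ with a Zariski-open subset of $\mathbb C^B$.

Then $V\cap X^\circ$ is a connected component of $X^\circ\cap\mathbb H^N$.

A *corner* is a real point $t\in\overline V\cap X^\circ$ at which some real tangent vector $y$ satisfies $dx_k(y)>0$ for all $k$.

Corners exist. Indeed, the boundary points of the disks in Lemma 3.4 fill an open subset of $\mathbb R^B$ as the base point and direction vary. On such a disk every coordinate is a real rational map $\mathbb H\to\mathbb H$. So it has positive derivative at real points where it is finite.

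**Lemma 6.1.** *Let $t$ be a corner. Then all points of $X\cap\mathbb H^N$ near $t$ lie in $V$. There is a unique good basis $B$, the corner basis, such that every $dx_k(t)$ is a nonnegative combination of the $dx_a(t)$, $a\in B$. Moreover, some $\omega$ with distinct entries lies in $T_B(p)$ for generic points $p$ arbitrarily near $t$.*

*Proof.* Work in a chart defined over $\mathbb R$. Moving in the direction $iy$ increases every $\operatorname{Im}x_k$. This joins any point of $X\cap\mathbb H^N$ near $t$ to a small ball around a fixed point $t+i\varepsilon_0y$. The first assertion follows.

Take generic points $p_\varepsilon=t+i\varepsilon y+o(\varepsilon)$. Then
$$\varepsilon\ell_k\to\lambda_k:=\frac{dx_k(t)}{dx_k(t)(y)}.$$
For generic $y$, the $\lambda_k$ satisfy Proposition 4.3(1). By (5.1), there are a basis $B$ and $\omega\in\mathbb T^B$ with $|\lambda_k(\omega)|<1$ for $k\notin B$. We may take the entries of $\omega$ distinct. Then $\omega\in T_B(p_\varepsilon)$ for small $\varepsilon$.

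Write $\lambda_k=\sum_{a\in B}A_a\lambda_a$. The $A_a$ are real and sum to $1$. For a Roman triple $\{a,b,k\}$ we have $A_aA_b\ne0$, and $|A_a\omega_a+A_b\omega_b|=1$ only if $\omega_a=\omega_b$. So all walls converge to diagonals $\omega_a=\omega_b$.

By Proposition 4.3(3), every $|\lambda_k|$ is at most $1$ on a whole component of the complement of the diagonals. For each $a$, the closure of that component contains the point with $\omega_a=-1$ and all other entries $1$. Thus $|1-2A_a|\le1$, and so $A_a\ge0$. Uniqueness holds because no two $dx_k(t)$ are proportional. ∎

In corner coordinates $x_B$, we have $\partial_ax_k(t)>0$ unless $x_k$ is independent of $x_a$. So the points near $t$ with all $\operatorname{Im}x_a\ge0$ lie in $\overline V$. At such a point, $x_k\in\mathbb H$ as soon as one variable on which it depends is in $\mathbb H$.

Call $k$ *facial* if at some point of $\overline V\cap X^\circ$ the coordinate $x_k$ is real and all the others lie in $\mathbb H$. Every element of a corner basis is facial.

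**Lemma 6.2.** *Let $Z\subset\overline V\cap X^\circ$ be a connected piece of a complex curve on which $d-1$ independent coordinates are real constants. Suppose $x_k$ and $x_l$ take values in $\mathbb H$ on $Z$, and $k$ is facial. Then $|\ell_l|\le|\ell_k|$ along $Z$. If $l$ is facial too, then $x_k\sim x_l$ on $Z$.*

*Proof.* For every regular $p\in V$, the index $k$ is active for some pair $(p,q)$. By Lemma 3.3, there is a tangent vector at $p$ with $|\ell_k|=1=\max_j|\ell_j|$.

Let $p$ tend to a point of $Z$. The vectors stay bounded, and any limit $v$ is annihilated by the differentials of the real coordinates. So $v$ is tangent to $Z$, and $|\ell_l(v)|\le1=|\ell_k(v)|$. The last assertion follows by symmetry. ∎

Applying this to the coordinate lines near a corner gives:

> **(6.1)** A facial coordinate has degree at most one in each variable of any corner basis.

**Proof of Theorem 3.2 for $d=2$.** Let $\{a,b\}$ be the basis at a corner $t$. By (6.1) and Lemma 4.1, every other facial coordinate satisfies $x_l\sim e_{I_l}(x_a)e_{J_l}(x_b)$. Its partial derivatives at $t$ are positive, so $t_a\notin\overline{I_l}$ and $t_b\notin\overline{J_l}$.

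Apply Lemma 6.2 to level curves of $x_l$ near a point where only $x_l$ is real. Every other facial coordinate is $\sim x_a$ on these curves. By (4.1), any two of the rectangles share a singular point. So either all of them share one, or there are three rectangles whose singular points are the three pairs from a set of three points.

In the second case, move $t$ to $(\infty,\infty)$, so that the rectangles are bounded. The three points form a chain from north-west to south-east. So one rectangle strictly contains another. The sum $\arg e_I(x_a)+\arg e_J(x_b)$ is strictly larger for the larger rectangle. Hence the coordinate of the smaller rectangle cannot be real while the remaining coordinates lie in $\mathbb H$. This contradicts faciality.

So there is a common singular point. Moving it to $(\infty,\infty)$ makes all facial coordinates linear fractional. They therefore define a Roman surface or a bidisk, which we identify with a domain $\Omega\subset\mathbb H^2$.

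At a boundary point of $V$ in $\Omega\cap X^\circ$, no facial coordinate is real. So at least two coordinates are real there. Such points lie in a set of real codimension two, so $V\cap X^\circ$ is dense in $\Omega$. By Riemann's extension theorem, each coordinate extends to a holomorphic map $\Omega\to\mathbb H$. Thus $V$ is a graph over this surface. ∎

## 7. Dimension at least three

Let $d\ge3$, and fix a corner $t$ with basis $B$. Move $t$ slightly so that each coordinate has its generic degree on each coordinate line through $t$.

Fix $a\in B$. Put $B'=B\setminus\{a\}$, and let $E$ be the line $\{x_b=t_b:\ b\in B'\}$, parametrized by $x_a$. For each coordinate $x_l$ depending on $x_a$, define the rational functions
$$u_b^l=\partial_bx_l/\partial_ax_l,\qquad b\in B'.$$
We write $u_b^l(s)$ for the value at the point $x_a=s$ of $E$. By the choice of $X^\circ$, if $u_b^l=u_b^m$ at one point of $X^\circ$, then $u_b^l\equiv u_b^m$. If this holds for every $b$, then $l=m$.

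### Step 1. Corners along $E$

Consider the points of $E\cap X^\circ\cap\overline V$ at which all coordinates depending on $x_a$ lie in $\mathbb H$. They form a nonempty open subset of $E$, since near such a point $X\cap\mathbb H^N$ is given by $\operatorname{Im}x_b>0$ for $b\in B'$. On this subset Lemma 6.2 gives $|\ell_l|\le|\ell_a|$. So the subset is also closed in $E\cap X^\circ\cap\{x_a\in\mathbb H\}$.

Hence the upper half of $E$ lies in $\overline V$, and each coordinate depending on $x_a$ maps it into $\mathbb H$. Every real point $s$ of $E\cap X^\circ$ is therefore a corner: take $y_a=1$ and the other $y_b$ small and positive. Call such $s$ *admissible*.

At $s$, write $dx_b$, for $b\in B'$, as a nonnegative combination of the corner basis. Only coordinates independent of $x_a$ can occur. Their differentials are nonnegative combinations of the $dx_c$, $c\in B'$. So $b$ itself belongs to the corner basis.

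That basis is therefore $B'\cup\{k(s)\}$ for a facial index $k(s)$, and
$$u_b^{k(s)}(s)\le u_b^l(s)\qquad\text{for all }l\text{ and all }b\in B'.\tag{7.1}$$
The index $k(s)$ is locally constant in $s$, and $k(t_a)=a$.

### Step 2. Combining the minimizers

Let $\Lambda$ be the set of coordinates of degree one in $x_a$. By (6.1), it contains every $k(s)$.

**Lemma 7.1.** *Given admissible $s_b$ for $b\in B'$, there is $l\in\Lambda$ with $u_b^l\equiv u_b^{k(s_b)}$ for every $b\in B'$.*

*Proof.* After a real affine change of $x_a$, the point $x_a=i$ of $E$ lies in $X^\circ$. Choose generic numbers $y_b>0$. Take generic points $p_\varepsilon\in V$ with $x_a=i+O(\varepsilon^2)$ and $x_b=t_b+i\varepsilon y_b+O(\varepsilon^2)$.

For $l\in\Lambda$, the function $u_b^l(s)$ is a real polynomial of degree at most two, and
$$x_l\sim x_a+\sum_bu_b^l(x_a)(x_b-t_b)+O\big(|x_{B'}-t_{B'}|^2\big).$$
Consider a tangent vector at $p_\varepsilon$ with $\ell_a=1+O(\varepsilon)$ and $\ell_b=\omega_b=(s_b+i)/(s_b-i)$. Expanding gives
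$$\log\Big|\frac{\ell_l}{\ell_a}\Big|=\varepsilon\sum_by_b\Big(\operatorname{Re}\big[u_b^l(i)(\omega_b-1)\big]-\operatorname{Im}(u_b^l)'(i)\Big)+O(\varepsilon^2)=-2\varepsilon H_l+O(\varepsilon^2),$$
where
$$H_l=\sum_b y_b\,\frac{u_b^l(s_b)}{1+s_b^2}.$$
The $H_l$ are distinct real-analytic functions on $\mathbb T^{B'}$.

Off the diagonals $\omega_b=\omega_c$, every $k\notin\Lambda\cup B'$ has $\lim|\ell_k|<1$. If $x_k$ depends on $x_a$, this is the Schwarz lemma on $E$. If it does not, $\ell_k$ tends to a convex combination of at least two of the $\omega_b$. So if $H_l$ is the strict minimum at a point off the diagonals, that point lies in $T_{B'\cup\{l\}}(p_\varepsilon)$ for small $\varepsilon$. Here we rotate $\ell_l$ so that $\ell_l=\ell_a+O(\varepsilon)$, and normalize vectors by $\ell_l=1$.

Along a subsequence, the walls of all the bases $B'\cup\{l\}$ converge. The limits are hypersurfaces $\omega_b=\text{const}$ or, as in Lemma 6.1, diagonals. These hypersurfaces, together with all diagonals, cut $\mathbb T^{B'}$ into cells. By Proposition 4.3(3), a single $H_l$ is minimal throughout each cell.

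Let $l$ and $m$ be the minimizers on two cells with a common face. Put $\delta_b=u_b^l(i)-u_b^m(i)$. Then
$$H_l-H_m=\text{const}-\tfrac12\sum_b y_b\operatorname{Re}(\delta_b\omega_b)$$
vanishes on that face. There are two cases.

- If the face lies in $\omega_b=\text{const}$, then $\delta_c=0$ for all $c\ne b$.
- If it lies in $\omega_b=\omega_c$, then $y_b\delta_b+y_c\delta_c=0$ and the other $\delta$'s vanish. Since $y$ is generic, they all vanish.

So the function $u_b^l$ of the minimizer changes only when $\omega_b$ crosses one of finitely many values. In particular, it depends only on $s_b$. When all the $s_c$ are close to one admissible $s$, the minimizer is $k(s)$ by (7.1). The lemma follows, since we may perturb the given $s_b$ without changing $k(s_b)$. ∎

### Step 3. The monomials

Put $\sigma_I=e_I'/e_I$. This function is negative on $I$, and $\sigma_I(\tau)=\int_I(r-\tau)^{-2}\,dr$ for real $\tau\notin\overline I$.

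Call a function $u_b^{k(s)}$ a *$b$-piece* if it is not identically zero. Apply Lemma 7.1 with $s_b=s$ and $s_c=t_a$ for $c\ne b$. It shows that a $b$-piece equals $u_b^j$ for a coordinate $j\in\Lambda$ depending only on $x_a$ and $x_b$.

On $(x_a,x_b)$-planes, $x_j$ and $x_{k(s)}$ have the same level curves and have degree one in $x_a$. So they differ there by a Möbius map. By (6.1), $x_j$ has degree one in $x_b$ as well. By Lemma 4.1, $\{a,b,j\}$ is Roman, and the piece has the form
$$u_b^j=\sigma_J(x_b)/\sigma_I(x_a),\qquad t_a\notin\overline I,\quad t_b\notin\overline J.\tag{7.2}$$
Conversely, every Roman triple $\{a,b,j\}$ satisfies (7.2), so $u_b^j<0$ on $I$. By (7.1), a $b$-piece then exists. Thus $b$-pieces exist exactly when $b$ is a neighbour of $a$ in $\Gamma_B$.

Suppose $a$ has two neighbours $b,c$. Take any $b$-piece $u_b$ and any $c$-piece $u_c$. By Lemma 7.1, the vector fields $\partial_b-u_b\partial_a$ and $\partial_c-u_c\partial_a$ annihilate a common $x_l$ with $l\in\Lambda$. Their bracket $(u_b\partial_au_c-u_c\partial_au_b)\partial_a$ must therefore vanish. So the two pieces have the same arc $I$.

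Hence all pieces, for all neighbours of $a$, have the same arc $I_a$. For $s\in I_a$, (7.1) selects for each neighbour $b$ the piece with the largest $\sigma_J(t_b)$. Call its second arc $J_{ab}$. Then $k_a:=k(s)$ does not depend on $s\in I_a$, and
$$x_{k_a}\sim e_{I_a}(x_a)\prod_{b\text{ neighbour of }a}e_{J_{ab}}(x_b).\tag{7.3}$$
Outside $\overline{I_a}$ the pieces are positive, so $k(s)=a$ there. Thus (7.1) says that, for every $l$ and every neighbour $b$,
$$u_b^l(s)\ge\frac{\sigma_{J_{ab}}(t_b)}{\sigma_{I_a}(s)}\quad\text{on }I_a,\qquad u_b^l(s)\ge0\quad\text{off }\overline{I_a}.\tag{7.4}$$

For two neighbours $b,c$ of $a$, (7.3) shows that $\partial_cx_{k_a}/\partial_bx_{k_a}$ is negative on part of the $x_b$-line through $t$. By (7.1) for that line, $b$ and $c$ are neighbours. Since $\Gamma_B$ is connected and $d\ge3$, it is a complete graph.

So (7.3) and (7.4) hold for every $a\in B$. By (7.4), $J_{ab}\subset I_b$, and the rectangle of every Roman triple $\{a,b,j\}$ lies in $I_a\times I_b$.

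We claim that $J_{ab}=I_b$. Apply (6.1) to the facial coordinate $k_b$ and the corner basis $B'\cup\{k_a\}$. By (4.1), the rectangles $I_a\times J_{ab}$ and $J_{ba}\times I_b$ share a singular point. In particular $J_{ba}$ and $I_a$ share an endpoint.

Take $l=k_b$ in (7.4), and let $s\in J_{ba}$ tend to that endpoint. Both $\sigma_{I_a}(s)$ and $\sigma_{J_{ba}}(s)$ are negative, and their ratio tends to $1$. We obtain $\sigma_{I_b}(t_b)\le\sigma_{J_{ab}}(t_b)$. As $J_{ab}\subset I_b$, the claim follows.

Put $z_a=e_{I_a}(x_a)$. Lemma 7.1 now shows that **every product $\prod_{a\in S}z_a$, $\emptyset\ne S\subset B$, is a coordinate of $V$ up to $\sim$**. The sum $\sum\arg z_a$ is small near $t$ and never equals $\pi$ on $V$. So $x_B$ maps $V$ into
$$U=\Big\{x\in\mathbb H^B:\ \sum_a\arg z_a<\pi\Big\}.$$

### Step 4. $V$ is a graph over $U$

For $x\in U$ and $\omega\in\mathbb T^B$, let $g_a:\mathbb D\to\mathbb H$ be the conformal map with $g_a(0)=x_a$ and $\arg g_a'(0)=\arg\omega_a$. The arcs $g_a^{-1}(\overline{I_a})$ have total length less than $2\pi$.

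Let $\Delta(x)$ be the set of $\omega$ for which these arcs are disjoint and lie in a fixed cyclic order, chosen below. It is nonempty and connected, and the set of pairs $(x,\omega)$ with $\omega\in\Delta(x)$ is open.

The two walls of a Roman triple with rectangle $I\times J$ occur when $g_a^{-1}(I)$ and $g_b^{-1}(J)$ lie end to end. Indeed, $e_I(g_a)e_J(g_b)$ is then a conformal map onto $\mathbb H$. Since $I\times J\subset I_a\times I_b$, the set $\Delta(x)$ lies in a single chamber at each point of $V\cap X^\circ$.

Let $W$ be the set of points of $V\cap X^\circ$ at which all $|\ell_k|\le1$ on $\Delta(x)$.

- $W$ is closed, by continuity.
- $W$ is open. At a point of $W$, the set $\Delta(x)$ meets $T_B$, because no $|\ell_k|$ with $k\notin B$ is constant on $\mathbb T^B$. This persists nearby. By Proposition 4.3(3), all nearby generic points lie in $W$, and hence all nearby points do.
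- $W$ is nonempty for a suitable cyclic order. As $x\to t$ the arcs shrink to points, and these are distinct when the $\omega_a$ are. So Lemma 6.1 gives a generic point at which $\Delta(x)$ meets $T_B$.

Thus $W=V\cap X^\circ$. It follows that $|dx_k|\le C(x)\operatorname{Im}x_k$ on $V\cap X^\circ$, with $C$ locally bounded on $U$. Since $dx_k\ne0$ on $X^\circ$, the set $V\cap X^\circ$ has no boundary point in the connected set $U\cap X^\circ$. So these two sets coincide.

By Riemann's extension theorem, each $x_k$ extends to a holomorphic map $U\to\mathbb H$. Hence $V$ is a graph over $\mathcal S_d$. This completes the proofs of Theorem 3.2 and Theorem A. ∎

## 8. Extension from Roman surfaces

We use two known results.

**Agler's interpolation theorem** ([1]; [2, Chapter 11]). Let $f$ be a function on a finite set $\{p_r\}\subset\mathbb D^N$. Suppose $\|f(T)\|\le1$ whenever $T_1,\dots,T_N$ are contractions on a Hilbert space with a basis $(e_r)$ of joint eigenvectors having joint eigenvalues $p_r$. Then $f$ extends to a Schur–Agler function.

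**Rellich's theorem** ([6, Chapter II, §6]). A matrix function that is holomorphic near a real point and self-adjoint on the real axis has the form $\sum y_i(x)E_i(x)$ there. The $y_i$ are holomorphic, and the $E_i$ are holomorphic complementary projections that are orthogonal for real $x$.

The matrix pencil below comes from Livšic's theory of commuting non-selfadjoint operators [11]. Its use is analogous to the distinguished varieties of [4, 13].

**Proposition 8.1.** *Every holomorphic $f:L\to\overline{\mathbb D}$ on a Roman surface extends to a Schur–Agler function.*

*Proof.* By normal families, it suffices to check Agler's condition on finite subsets of $L$. Use half-plane coordinates with $p=(1,x,y)$, where $x=x_1$ and $y=x_2$. The contractivity condition becomes $\operatorname{Im}T_j\ge0$. Add to the inner product a small multiple of the one that makes $(e_r)$ orthonormal. This lets us assume $\operatorname{Im}T_j>0$.

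Put $P=(I,T_1,T_2)$ and
$$A=\operatorname{Im}T_1,\qquad B=\operatorname{Im}T_2,\qquad C=\operatorname{Im}(T_1^*T_2).$$
For $h\ne0$, let $m(h)=(\langle Ch,h\rangle,-\langle Bh,h\rangle,\langle Ah,h\rangle)\in\mathbb R^3$. Since $b_j\cdot P=T_j(a_j\cdot P)$ and $a_j\cdot P$ is invertible,
$$v_j\cdot m(h)=\operatorname{Im}\langle(b_j\cdot P)h,(a_j\cdot P)h\rangle>0.\tag{8.1}$$

Define $M(x)=A^{-1}(xB-C)$. For real $x$, it is self-adjoint in the inner product $\langle A\,\cdot,\cdot\rangle$. Commutativity gives $AT_2=BT_1-C$. So if $p_r$ has first coordinates $(\xi_r,\eta_r)$, then $M(\xi_r)e_r=\eta_re_r$.

Suppose $x\in\mathbb H$ and $M(x)h=yh$ with $h\ne0$. Then $m(h)\cdot(1,x,y)=0$. So $n(1,x,y)$ is a multiple of $m(h)$, and the third components show that the multiple is positive. By (8.1), $(x,y)$ defines a point of $L$.

The holomorphic functional calculus in $y$ therefore defines a holomorphic matrix function $\Phi(x)=f(x,M(x))$ on $\mathbb H$. Near a real point, Rellich's theorem gives $\Phi(x)=\sum f(x,y_i(x))E_i(x)$. The same holds near $\infty$, by applying the theorem to $M(x)/x$. So in the norm defined by $A$, we have $\limsup\|\Phi\|\le1$ at every boundary point. Hence $\|\Phi\|\le1$ on $\mathbb H$.

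Since $\Phi(\xi_r)e_r=f(p_r)e_r$, positivity of the Pick kernel of $\Phi$ gives
$$\Big[\big(1-f(p_r)\overline{f(p_s)}\big)\,\frac{2i\,\langle Ae_r,e_s\rangle}{\xi_r-\bar\xi_s}\Big]_{r,s}\ge0.$$
The fraction equals $\langle e_r,e_s\rangle$. So this inequality says exactly that $\|f(T)\|\le1$. ∎

## 9. Proof of Theorem B

**Lemma 9.1.** *There is a polynomial $F$ with $\sup_{K\times\mathbb D}|F|<1$, and there are three points of $K\times\mathbb D$, such that every function in $H^\infty(\mathbb D^4)$ agreeing with $F$ at these points has norm at least $1$.*

*Proof.* Let $R=x_1+x_2+x_3-x_1x_2-x_2x_3-x_3x_1$. Fix $0<a<1$, and put
$$\zeta=e^{2\pi i/3},\qquad b(\lambda)=\lambda\frac{\lambda-a}{1-a\lambda},\qquad b_j(\lambda)=b(\zeta^j\lambda).$$
A direct calculation gives
$$b_1+b_2+b_3=b_1b_2+b_2b_3+b_3b_1=\frac{3a(1-a^2)\lambda^3}{1-a^3\lambda^3}.$$
So $R(-b_1,-b_2,-b_3)$ has a triple zero at $0$ and no other zero in $\overline{\mathbb D}$.

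Let $\varphi_j=m\circ(-b_j)$, where $m$ is an automorphism close to the identity with $m(0)\ne0$. Then $R\circ\varphi$ has three zeros $\lambda_1,\lambda_2,\lambda_3$ in $\mathbb D$ and none on $\mathbb T$. They are distinct, because $R\circ\varphi$ is invariant under $\lambda\mapsto\zeta\lambda$ and does not vanish at $0$.

Write $\varphi_j=\tilde q_j/q_j$, where $q_j$ has no zeros in $\overline{\mathbb D}$ and $\tilde q_j(w)=w^2\overline{q_j(1/\bar w)}$. For small $\delta>0$ put
$$F(x,w)=w^2+\delta\sum_{j=1}^3q_j(w)^2\,\big(x_j-\varphi_j(w)\big).$$
For $|w|=1$,
$$\bar w^2F=\Big(1-\delta\sum|q_j|^2\Big)+\delta\sum|q_j|^2\,x_j\overline{\varphi_j(w)}.$$
This is a convex combination of points of $\overline{\mathbb D}$. It has modulus less than $1$ unless $x=\varphi(w)$, and $\varphi(w)\notin\overline K$. By compactness and the maximum principle in $w$, $\sup_{K\times\mathbb D}|F|<1$.

Suppose $G$ agrees with $F$ at the three points $(\varphi(\lambda_i),\lambda_i)$. Then $\lambda^2-G(\varphi(\lambda),\lambda)$ has three zeros in $\mathbb D$. By Rouché's theorem, $\|G\|_\infty\ge1$. ∎

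We must also show that additional graph coordinates cannot remove this obstruction.

**Lemma 9.2.** *There is no holomorphic $f:K\times\mathbb D\to\mathbb D^m$ with the following property: for every $G\in H^\infty(\mathbb D^4)$ there is $\tilde G\in H^\infty(\mathbb D^{4+m})$ such that*
$$\|\tilde G\|_\infty\le\sup_{K\times\mathbb D}|G|,\qquad \tilde G(x,w,f(x,w))=G(x,w)\ \text{ on }K\times\mathbb D.\tag{9.1}$$

*Proof.* Suppose $f$ exists. The property is preserved by automorphisms of the variable $w$ and of the target. It also passes to locally uniform limits with values in $\mathbb D^m$.

For a component $f_j$ and points $x,x'\in K$, put $g=f_j(x,\cdot)$, $h=f_j(x',\cdot)$ and $u=-\log(1-\rho(g,h)^2)$. The function $u$ is bounded, since $\rho(g,h)\le\rho_3(x,x')$. Differentiating gives
$$\partial\bar\partial u\ge\rho(g,h)^2\Big(\frac{|g'|^2}{(1-|g|^2)^2}+\frac{|h'|^2}{(1-|h|^2)^2}\Big).\tag{9.2}$$

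Sum these functions, with small positive weights, over all $j$ and a countable dense set of pairs $(x,x')$. This gives a bounded subharmonic function $\Psi$, so $\int(1-|w|)\,\Delta\Psi<\infty$. There is a disjoint family of hyperbolic unit disks whose centres violate the Blaschke condition. So the $\Delta\Psi$-mass tends to $0$ along some sequence of these disks.

Move their centres to $w=0$, normalize $f$ to vanish at a fixed base point, and pass to a limit. For the limit map, the right side of (9.2) vanishes for $w$ near $0$. By analyticity,
$$\big(f_j(x,w)-f_j(x',w)\big)\,\partial_wf_j(x,w)\equiv0.$$
So each $f_j$ depends only on $x$ or only on $w$.

By Proposition 8.1, $f$ then extends to a holomorphic map $\mathbb D^4\to\mathbb D^m$. Substituting this extension into (9.1), with $G=F$, contradicts Lemma 9.1. ∎

**Proof of Theorem B.** Retracts have the extension property. So do graphs over Roman surfaces, by Proposition 8.1. The property passes from $\widehat V$ to $V$, because suprema over the two sets agree.

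Conversely, suppose $V$ has the extension property. Let $Z$ be the common zero set of all functions in $H^\infty(\mathbb D^N)$ that vanish on $V$. Clearly $\widehat V\subset Z$. If $G$ is a norm-preserving extension of $F|_V$, then $F=G$ on $Z$. This gives $Z\subset\widehat V$. So $\widehat V=Z$ is analytic and has the extension property.

By Lemma 3.1 and Theorem 3.2, $\widehat V$ is a graph over a product of disks, Roman surfaces and simplex tubes. Suppose this product is neither a polydisk nor a single Roman surface.

We claim that there are four coordinates with the following property. After automorphisms depending on $\varepsilon$, they map $\widehat V$ into $K\times\mathbb D$, and this map has holomorphic right inverses on open sets that exhaust $K\times\mathbb D$ as $\varepsilon\to0$. There are two cases.

*Some factor is $\mathcal S_n$ with $n\ge3$.* Take $x_1$, $x_2$, $x_1x_2$ and $w=(x_3-1)/\varepsilon\in\mathbb H$. For the right inverse, put $x_3=1+\varepsilon w$ and $x_a=1+i\varepsilon$ for $a\ge4$. Keep the other factors constant.

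*There is a Roman factor $L$ and at least one other factor.* Let $w$ be a coordinate that parametrizes a geodesic in the other factor. The vectors $v_j$ of $L$ generate the cone over a convex polygon. Take three consecutive vertices $v_1,v_2,v_3$ as the standard basis of $\mathbb R^3$. The corresponding three coordinates map $L$ into the copy of $K$ given by $n_1,n_2,n_3>0$.

Every other vertex has the form $(\alpha,\beta,\gamma)$ with $\alpha,\gamma>0$. The map $p\mapsto(p_1,\varepsilon p_2,p_3)$ acts on the three chosen coordinates by automorphisms. It turns the remaining inequalities defining $L$ into
$$\alpha n_1+\varepsilon\beta n_2+\gamma n_3>0.$$
These regions exhaust $K$, which proves the claim.

Normalize the remaining coordinates of the right inverses to vanish at a base point. A subsequence converges to a holomorphic map $f:K\times\mathbb D\to\mathbb D^m$. Given $G\in H^\infty(\mathbb D^4)$, apply the extension property of $\widehat V$ to $G$ composed with the four coordinates. By Montel's theorem, a limit of the resulting extensions satisfies (9.1). This contradicts Lemma 9.2. ∎

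## References

1. J. Agler, On the representation of certain holomorphic functions defined on a polydisc, *Oper. Theory Adv. Appl.* 48 (1990), 47–66.
2. J. Agler and J. E. McCarthy, *Pick Interpolation and Hilbert Function Spaces*, Amer. Math. Soc., 2002.
3. J. Agler and J. E. McCarthy, Norm preserving extensions of holomorphic functions from subvarieties of the bidisk, with an appendix by P. J. Thomas, *Ann. of Math.* 157 (2003), 289–312.
4. J. Agler and J. E. McCarthy, Distinguished varieties, *Acta Math.* 194 (2005), 133–153.
5. L. F. Heath and T. J. Suffridge, Holomorphic retracts in complex $n$-space, *Illinois J. Math.* 25 (1981), 125–135.
6. T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.
7. Ł. Kosiński and J. E. McCarthy, Extensions of bounded holomorphic functions on the tridisk, *Rev. Mat. Iberoam.* 36 (2020), 791–816.
8. Ł. Kosiński and J. E. McCarthy, Carathéodory sets in the tridisk, *Rev. Mat. Iberoam.* 42 (2026), 393–404.
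9. Ł. Kosiński and J. E. McCarthy, Totally geodesic sets and Carathéodory geometry in the polydisk, arXiv:2611.28931.
10. Ł. Kosiński and W. Zwonek, Extension property and universal sets, *Canad. J. Math.* 73 (2021), 717–736.
11. M. S. Livšic, N. Kravitsky, A. S. Markus and V. Vinnikov, *Theory of Commuting Nonselfadjoint Operators*, Kluwer, 1995.
12. K. Maciaszek, On polynomial extension property in $N$-disc, *Complex Anal. Oper. Theory* 13 (2019), 2771–2780.
13. S. Pal and O. M. Shalit, Spectral sets and distinguished varieties in the symmetrized bidisc, *J. Funct. Anal.* 266 (2014), 5779–5800.
14. W. Rudin, *Function Theory in Polydiscs*, Benjamin, 1969.
15. N. Sibony, Prolongement des fonctions holomorphes bornées et métrique de Carathéodory, *Invent. Math.* 29 (1975), 205–230.
16. S. Zając, Complex geodesics in convex tube domains, arXiv:1303.0014.
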